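# Weakly interacting tree-weighted planar maps converge to Liouville quantum gravity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the universality class of spanning tree weighted planar maps is stable under small local perturbations. Reweight the model by any sufficiently weak finite-range interaction between the tree, the vertex and face degrees, and spins on the vertices and faces. Then the partition function for $n$ edges is asymptotic to $C\mathsf g^nn^{-3}$, and the decorated map converges in the peanosphere sense to the $\sqrt2$-Liouville quantum gravity sphere decorated by $\mathrm{SLE}_8$. No exact solvability of the perturbed model is assumed. The proof is a convergent renormalization scheme for a transfer operator acting on two stacks, together with a rerooting argument which shows that the parameter $\gamma$ is not renormalized.

## 1 Introduction

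A random planar map coupled to a statistical physics model is a discrete model of two-dimensional gravity with matter. The prediction of [KPZ88, Dav88, DK89] has two parts. The scaling limit should be a Liouville quantum gravity (LQG) surface, and this limit should be *universal*: it should depend on the central charge $\mathbf c$ of the matter and on no other feature of the microscopic weights.

The first part has been proved for a number of models, in three topologies.

1. *Peanosphere convergence*, that is, convergence of the contour functions of a pair of trees which encode the map. See [She16, GKMW18, KMSW19].
2. *Metric convergence.* See [LG13, Mie13] for uniform maps and [OAI26b] for Fortuin–Kasteleyn (FK) and tree-weighted maps.
3. *Conformal convergence.* See [OAI26a] for FK maps. For tree-weighted maps, Holden [Hol26] treated the Tutte embedding, and Holden and Yu [HY26] treated circle packing and Riemann uniformization.

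For $\mathbf c\ne0$, these theorems concern special weights, for which a bijection generates the map from independent random variables. A generic perturbation of the weights, however small, destroys this structure.

In this paper we prove the second part of the prediction in a neighborhood of the tree-weighted model, which has $\mathbf c=-2$. We obtain the exact counting exponent and the peanosphere limit for all sufficiently weak interactions of a given range.

### 1.1 Background and context

#### 1.1.1 Tree-weighted planar maps and the Mullin bijection

A *dart* of a planar map $M$ is an oriented edge. Let $\alpha$ be the permutation which reverses darts, and let $\sigma$ send a dart to the next one counterclockwise around its tail. A *tree-rooted map* $(M,\mathfrak e_1,\mathfrak T)$ is a planar map with a root dart and a spanning tree. The edges outside $\mathfrak T$ define a spanning tree $\mathfrak T_*$ of the dual map.

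Set $\nu\mathfrak e=\sigma\alpha\mathfrak e$ if the edge of $\mathfrak e$ is in $\mathfrak T$, and $\nu\mathfrak e=\sigma\mathfrak e$ otherwise. If $M$ has $n$ edges, then $\nu$ is a cycle of length $2n$, the tour of the tree. Write $\mathfrak e_{t+1}=\nu^t\mathfrak e_1$. Let $\mathcal L_t$ be the $\mathfrak T$-distance between the tails of $\mathfrak e_1$ and $\mathfrak e_{t+1}$, and let $\mathcal R_t$ be the $\mathfrak T_*$-distance between the faces to their right. This defines a bijection from tree-rooted maps with $n$ edges to nearest-neighbor walks $(\mathcal L_t,\mathcal R_t)_{0\le t\le 2n}$ in $\mathbb N_0^2$ which start and end at the origin [Mul67, Ber07].

#### 1.1.2 Local interactions

Fix $\ell\in\mathbb N$, a finite set $\mathbb S$ and weights $\pi_1,\pi_2:\mathbb S\to(0,\infty)$. A spin configuration $\mathsf s$ assigns an element of $\mathbb S$ to each vertex and each face.

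Let $\mathfrak e$ be a dart with tail $v$ and with the face $f$ to its right. Its *record* consists of $\mathsf s_v$, $\mathsf s_f$, $\min(\deg v,\ell)$, $\min(\deg f,\ell)$ and the indicator that its edge is in $\mathfrak T$. Its *view* is the list of the records of $g\mathfrak e$, where $g$ runs over all words of length at most $\ell$ in $\alpha,\sigma,\sigma^{-1}$. An *interaction* is an arbitrary real function $\phi$ on the finite set of views. Define
$$
\mathsf Z_n=\sum_{(M,\mathfrak e_1,\mathfrak T,\mathsf s)}\ \prod_v\pi_1(\mathsf s_v)\prod_f\pi_2(\mathsf s_f)\,\exp\Big(\sum_{\mathfrak e}\phi(\mathrm{view}(\mathfrak e))\Big),\tag{1.1}
$$
where $M$ has $n$ edges. Let $\mathbb P_n$ be the corresponding probability measure.

#### 1.1.3 Liouville quantum gravity and mating of trees

Consider the unit area $\gamma$-LQG sphere with an independent space-filling $\mathrm{SLE}_{16/\gamma^2}$ loop, parameterized by quantum area. By [DMS21, MS19], the left and right quantum boundary lengths of the curve form a Brownian excursion in the quadrant with correlation $-\cos(\pi\gamma^2/4)$, and this excursion determines the decorated surface. Peanosphere convergence means convergence of the rescaled walk $(\mathcal L,\mathcal R)$ to this excursion. The predicted polynomial correction to the partition function of rooted maps is $n^{-1-4/\gamma^2}$. The value $\mathbf c=-2$ corresponds to $\gamma=\sqrt2$, where the two coordinates are independent.

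### 1.2 Main results

For every $\ell,\pi_1,\pi_2$ there is $\varepsilon_*>0$ such that the following two theorems hold for all interactions with $\|\phi\|_\infty\le\varepsilon_*$.

**Theorem 1.1.** *There are constants $C,\mathsf g\in(0,\infty)$ such that $\mathsf Z_n\sim C\mathsf g^nn^{-3}$ as $n\to\infty$.*

**Theorem 1.2.** *There are constants $a_1,a_2\in(0,\infty)$ such that under $\mathbb P_n$, the process*
$$
\Big(\frac{\mathcal L_{\lfloor 2nt\rfloor}}{a_1\sqrt n},\ \frac{\mathcal R_{\lfloor 2nt\rfloor}}{a_2\sqrt n}\Big)_{t\in[0,1]}
$$
*converges in law, in the uniform topology, to a pair of independent standard Brownian excursions. That is, $(M,\mathfrak e_1,\mathfrak T)$ converges in the peanosphere sense to the unit area $\sqrt2$-LQG sphere decorated by an independent space-filling $\mathrm{SLE}_8$.*

Here is a concrete case. Write $\mathrm{ST}(M)$ for the number of spanning trees of $M$.

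**Corollary 1.3.** *Let $x_k,x_k^*$ be real numbers which vanish for $k\ge\ell$. Give a rooted map with $n$ edges the weight*
$$
\mathrm{ST}(M)\ \prod_ve^{x_{\deg v}}\prod_fe^{x^*_{\deg f}}\sum_{\mathsf s\in\{\pm1\}^{\mathcal VM}}\exp\Big(\beta\sum_{\{v,v'\}\in\mathcal EM}\mathsf s_v\mathsf s_{v'}\Big).
$$
*If $|\beta|$, $|x_k|$ and $|x_k^*|$ are small enough, then the total weight is asymptotic to $C\mathsf g^nn^{-3}$. A uniform spanning tree of the random map and its dual, rescaled by constant multiples of $n^{-1/2}$, converge to two independent Brownian continuum random trees.*

To our knowledge these statements are new even for the Ising weight alone, at any $\beta\neq0$. The closest earlier result is that of Gwynne, Kassel, Miller and Wilson [GKMW18]. They prove infinite-volume peanosphere convergence for a two-parameter deformation of the tree-weighted model, which depends on the root and is still generated by an i.i.d. word. Block weights on tree-rooted maps can be handled by generating functions [AFS24]. On Euclidean lattices, the analogous stability theorems are those for non-integrable Ising and dimer models [GGM12, GMT17].

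We do not prove metric or conformal convergence for $\phi\ne0$. Our interactions see short cycles around vertices and faces, but not short cycles which separate two large regions. Some restriction on the size of $\phi$ should be necessary, since critical spins are predicted to change $\mathbf c$.

### 1.3 Proof outline

At each time, the explored and unexplored parts of the map are separated by a branch of $\mathfrak T$ and a branch of $\mathfrak T_*$. In Section 2 we record the interaction across these branches in two stacks of letters, and write $\mathsf Z_n$ in terms of a transfer operator $T$. When $\phi=0$, only one letter is ever used and $T$ is a random walk. When $\phi\ne0$, the process remembers both stacks, and there is no spectral gap to perturb around.

In Section 3 we show that on a length scale $r$, a suitable conjugate of $T$ is close to a random walk, with an error that decays as a power of $r$. The error at one scale splits into three main kinds of terms.

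- *Bulk terms* are absorbed by changing the growth rate, the drift and the covariance.
- *Edge terms* involve nonzero letters near the top of one stack. They grow under rescaling. We remove them by applying a local change of basis at every level of that stack.
- *Corner terms* involve nonzero letters near the tops of both stacks. We remove them by a bounded conjugation.

What is left contracts at the next scale. All the conjugations preserve the lengths of the stacks, so they do not affect $(\mathcal L,\mathcal R)$.

The partition function is much smaller than the operator norm errors in this comparison. In Section 4 we therefore follow the initial state through the scales separately. In Section 5 we deduce convergence to a Brownian excursion with an unknown correlation. Since (1.1) does not depend on the root, the limit is invariant under rerooting, and this forces the correlation to be zero.

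Several tools come from elsewhere. The stack spaces are the full Fock spaces of free probability [VDN92], and the changes of basis are non-unitary versions of the endomorphisms of Cuntz [Cun80]. The iteration is in the spirit of KAM theory and of operator renormalization [BFS98], and Section 4 is in the spirit of [BKL94]. The use of Chebyshev polynomials goes back to [Car85]. The special role of rerooting for $\mathrm{SLE}_8$ also appears in [BGS22].

**Notation.** Constants $C$ may change from line to line. In Sections 2–4 they do not depend on $\phi$, on the scale, or on the scale ratio $K$ introduced in Section 3. Constants $C_K$ may also depend on $K$. We first choose $K$ large and then $\phi$ small.

## 2 Preliminaries

### 2.1 Random walks in a quadrant

The following is [DW15, Theorem 6] together with [DuW20, Theorem 4].

**Theorem 2.1.** *Consider a random walk on $\mathbb Z^2$ with bounded symmetric steps, which takes each of the steps $0,(\pm1,0),(0,\pm1)$ with positive probability. Write its correlation as $-\cos\theta$ with $\theta\in(0,\pi)$, and let $p=\pi/\theta$. The probability that it goes from $0$ to $0$ in $t$ steps inside $\mathbb N_0^2$ is asymptotic to a positive multiple of $t^{-p-1}$. Conditioned on this event and diffusively rescaled, the walk converges to the Brownian excursion $Z$ in the quadrant with the same covariance. In linear coordinates in which the covariance is the identity and the quadrant is $\{0<\arg z<\theta\}$, the density of $Z_t/\sqrt{t(1-t)}$ is proportional to $(\operatorname{Im}z^p)^2e^{-|z|^2/2}$.*

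On compact subintervals of $(0,1)$, the law of the increments of $Z$ is absolutely continuous with respect to that of Brownian motion.

### 2.2 Operators on two stacks

A *stack* is a finite word, read from top to bottom, over a finite alphabet with a distinguished letter $0$. Let $\mathcal F_1,\mathcal F_2$ be the complex $\ell^2$ spaces of stacks over two such alphabets. Let $\mathcal Q$ be a finite set with a distinguished element $\emptyset$, and set
$$\mathcal H=\mathcal F_1\otimes\mathcal F_2\otimes\ell^2(\mathcal Q).$$
We call the last factor the *head*, and write $P$ for the projection onto head $\emptyset$. Let $N_i$ be the length of stack $i$, and put $N=N_1+N_2$ and $J=(-1)^N$. An operator is *real* if its matrix is real, and *balanced* if it commutes with $N_1$ and $N_2$.

Let $\mathsf a_w$ be the isometry which puts the word $w$ on top of a stack. We say that an operator has *range* $m$ if it lies in the span $\mathcal A_m$ of the monomials
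$$\mathsf a_{w_1}\mathsf a_{w_1'}^*\otimes\mathsf a_{w_2}\mathsf a_{w_2'}^*\otimes B,\qquad |w_i|,|w_i'|\le m .$$
We have $\mathcal A_m\mathcal A_{m'}\subseteq\mathcal A_{m+m'}$. The balanced elements of $\mathcal A_m$ are spanned by the monomials with $|w_i|=|w_i'|$, and they form an algebra. For $\lambda>0$ let
$$\|V\|_\lambda=\inf\Big\{\sum_{m\ge0}e^{m/\lambda}\|V_m\|:\ V=\sum_mV_m,\ V_m\in\mathcal A_m\Big\}.$$
This norm dominates the operator norm $\|V\|$, is invariant under adjoints, and defines a Banach algebra $\mathcal B_\lambda$.

For $V\in\mathcal A_m$, the function $t\mapsto e^{\mathrm itN_i}Ve^{-\mathrm itN_i}$ is a trigonometric polynomial of degree at most $m$, bounded by $\|V\|$. Bernstein's inequality and the maximum principle give
$$\|[N_i,V]\|\le m\|V\|\quad(V\in\mathcal A_m),\qquad \|e^{N/2\lambda}Ve^{-N/2\lambda}\|\le\|V\|_\lambda\quad(V\in\mathcal B_\lambda).\tag{2.1}$$

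**Lemma 2.2.** *We have $\|V\|_{20\lambda}\le5\|V\|^{19/20}\|V\|_\lambda^{1/20}$.*

*Proof.* Choose a decomposition with $\sum e^{m/\lambda}\|V_m\|\le2\|V\|_\lambda$, and let $k=\lambda\log(\|V\|_\lambda/\|V\|)$. Then $\|\sum_{m>k}V_m\|\le2\|V\|$. So $\sum_{m\le k}V_m$ contributes at most $3e^{k/20\lambda}\|V\|$ to $\|V\|_{20\lambda}$. The other terms contribute at most $2e^{-19k/20\lambda}\|V\|_\lambda$. ∎

Next we define the changes of basis. Let $u=(u_1,u_2)$, where $u_i$ is a balanced finite-range operator on $\mathcal F_i$, and write $\|u\|=\|u_1\|+\|u_2\|$. Let $W$ be a balanced finite-range operator on $\mathcal H$. Let $U_i^{(k)}$ apply $e^{u_i}$ to the word formed by the bottom $k$ letters of stack $i$, and act as the identity if the stack has fewer than $k$ letters. The *gauge transformation*
$$\Gamma=\Gamma(u,W)=e^W\prod_{i=1,2}\big(\cdots U_i^{(3)}U_i^{(2)}U_i^{(1)}\big)$$
is in general unbounded. It acts invertibly on each of the finite-dimensional eigenspaces of $(N_1,N_2)$, and
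$$\|\Gamma^{\pm1}-1\|\le e^{\|W\|+h\|u\|}-1\quad\text{on }\{N=h\}.\tag{2.2}$$
Let $\partial_u$ be the derivation which vanishes on the head and satisfies $\partial_u\mathsf a=u_i\mathsf a$ and $\partial_u\mathsf a^*=-\mathsf a^*u_i$ whenever $\mathsf a$ puts one letter on stack $i$.

**Lemma 2.3.** *Suppose that $u,W$ have range at most $\lambda$, that $\|W\|\le1$, and that $\|u\|\le1/(20\lambda)$. Then $\|\Gamma V\Gamma^{-1}\|_{2\lambda}\le C\|V\|_\lambda$. The operator $\Gamma V\Gamma^{-1}$ has finite range if $V$ does. It is holomorphic in $(u,W)$, with derivative $\partial_uV+[W,V]$ at zero.*

*Proof.* Conjugation by $e^W$ is bounded on $\mathcal B_{2\lambda}$, and the two stacks can be treated in turn. So let $W=0$ and $u_2=0$. For one letter on the first stack,
$$\Gamma\mathsf a\Gamma^{-1}=e^{u_1}\mathsf a,\qquad\Gamma\mathsf a^*\Gamma^{-1}=\mathsf a^*e^{-u_1}.$$
This gives holomorphy and the derivative on each $\mathcal A_m$. By induction, $\Gamma\mathsf a_w\Gamma^{-1}$ is a combination of terms $\mathsf a_v\mathsf a_{v'}^*$ with $|v'|\le\lambda$ and $|v|=|v'|+|w|$, and similarly for $\mathsf a_w^*$. Hence $\Gamma V\Gamma^{-1}$ has range at most $m+\lambda$ if $V\in\mathcal A_m$.

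On vectors with $h\le N_1<h+m$, the operator $V$ commutes with $U_1^{(k)}$ for $k\le h-m$. The factors with $k>h+2m$ act trivially both before and after $V$. So at most $3m$ factors remain on each side, and $\Gamma V\Gamma^{-1}$ has norm at most $e^{6m\|u\|}\|V\|$ on these vectors. As $h$ runs over the multiples of $m$, each value of $N_1$ occurs in at most three of the images. Thus $\|\Gamma V\Gamma^{-1}\|\le\sqrt3\,e^{6m\|u\|}\|V\|$. The lemma follows by summing over $m$. ∎

Let $S_i$ put the letter $0$ on stack $i$, and set $S=S_1S_2$ and $\nabla_i=1-S_i$. By counting the zeros on top of the two stacks, we identify
$$\mathcal F_1\otimes\mathcal F_2=\ell^2(\mathbb N_0^2)\otimes\mathcal K,\qquad\mathcal K=\ker S_1^*\cap\ker S_2^*.$$
Then $S_1,S_2$ are the shifts on $\ell^2(\mathbb N_0^2)$. We write
$$\|Df\|=\|\nabla_1f\|+\|\nabla_2f\|+\|(1-P)f\|,$$
so that $\|(1-S^mP)f\|\le m\|Df\|$. The next lemma replaces an operator by a balanced one which acts in almost the same way when $Df$ is small.

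**Lemma 2.4.** *For real $V\in\mathcal A_m$ there is a real balanced $V^\flat\in\mathcal A_m$ such that*
$$\|V^\flat\|\le\|V\|,\qquad\|(V-V^\flat)f\|\le Cm\|V\|\,\|Df\|,\tag{2.3}$$
*and $\Theta V^\flat=\omega\Theta$ for a scalar $\omega$, where $\Theta=S^mS^{*m}P$. If $V$ acts on one stack only, then there is also a real balanced $V^\flat\in\mathcal A_m$ which acts on that stack only and satisfies (2.3).*

*Proof.* We can write $VS^mP=\sum_wE_w\,q_w(S_1,S_2)$, where the $q_w$ are polynomials of degree at most $2m$ in each variable. Here $w=(w_1,w_2,b)$ and $E_w=\mathsf a_{w_1}\otimes\mathsf a_{w_2}\otimes|b\rangle\langle\emptyset|$. Each $w_i$ has length at most $m$, and is empty or has a nonzero bottom letter. The operators $E_wS^m$ have orthogonal ranges, so
$$\|VS^{2m}Pf\|^2=\sum_w\|q_w(S_1,S_2)Pf\|^2.\tag{2.4}$$
It follows that $\sum_w|q_w(z)|^2\le\|V\|^2$ when $|z_1|=|z_2|=1$. Define
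$$V^\flat=\sum_wq_w(1,1)\,E_w\,S_1^{m-|w_1|}S_2^{m-|w_2|}\,S^{*m}.$$
The terms have orthogonal ranges, so $\|V^\flat\|\le\|V\|$. Only the term with $w_1,w_2$ empty and $b=\emptyset$ survives multiplication by $\Theta$.

The polynomials associated with $V-V^\flat$ vanish at $(1,1)$. By Bernstein's inequality, their $\ell^2$ norm is at most $Cm\|V\|(|1-z_1|+|1-z_2|)$. Thus (2.4) bounds $\|(V-V^\flat)S^{2m}Pf\|$ by $Cm\|V\|\|Df\|$, and (2.3) follows. For one stack, omit the other stack and the head throughout. ∎

### 2.3 Estimates for the reference walks

Write $S_i^{(d)}=S_i^d$ for $d\ge0$ and $S_i^{(d)}=(S_i^*)^{-d}$ for $d<0$. The *Toeplitz operator* with symbol $b(k)=\sum_db_de^{\mathrm id\cdot k}$ is $\mathrm{Toep}(b)=\sum_db_dS_1^{(d_1)}S_2^{(d_2)}P$. It is the compression to the quadrant of a convolution on $\mathbb Z^2$, and its norm is $\|b\|_\infty$.

For $c=(c_d)$ indexed by $d\in\{(1,0),(0,1),(1,1),(1,-1)\}$ and for $r\ge1$, let
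$$H_c=\mathrm{Toep}\Big(\sum_dc_d\,(2-2\cos d\cdot k)\Big)+(1-P),\qquad G_{r,c}=(1+r^2H_c)^{-1}.$$
Fix $y_1,y_2>0$ with $2y_1+2y_2=1$. Put $c^0=(y_1,y_2,0,0)$, $H=H_{c^0}$ and $G_r=G_{r,c^0}$. Thus
$$1-H=\sum_iy_i(S_i+S_i^*)P,\qquad\partial_uH=\sum_iy_i(u_i\nabla_i-\nabla_i^*u_i)P.\tag{2.5}$$
We call $c$ *admissible* if it has nonnegative entries and lies in a small fixed neighborhood of $c^0$. In that case $0\le H_c\le3$. Let $\Sigma=\{\mu:0<|\mu|\le2,\ |\arg\mu|\le5\pi/6\}$.

**Lemma 2.5.** *There is a constant $A_0\ge1$ such that the following holds with $A=20A_0$. Let $c$ be admissible, $\mu\in\Sigma$ and $G=\mu(\mu+H_c)^{-1}$.*

1. *For each $m\ge0$ there is a polynomial $\chi_m$ in $H_c$, real if $\mu$ is real, such that $(1-\chi_m)G\in\mathcal A_m$ and $\|\chi_m\|\le Ce^{-2m\sqrt{|\mu|}/A_0}$.*
2. *For $B\in\mathcal A_1$ we have $\|BG\|_{A_0/\sqrt{|\mu|}}\le C\|BG\|$.*
3. *If $v$ is supported on $\{N\le m\}$ and $k\in\{1,2\}$, then $\|e^{N/2Ar}G_{r,c}^kv\|\le Ce^{m/2Ar}\|G_{r,c}^kv\|$.*

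*Proof.* For $m<|\mu|^{-1/2}$ take $\chi_m=1$. Otherwise take $\chi_m=\mathsf C_m(1-2H_c/3)/\mathsf C_m(1+2\mu/3)$, where $\mathsf C_m$ is the Chebyshev polynomial. As a polynomial in $H_c$, this equals $1$ at $-\mu$, so $(1-\chi_m)G$ is a polynomial of degree less than $m$. We can write $1+2\mu/3=\cosh\zeta$ with $\operatorname{Re}\zeta\ge\sqrt{|\mu|}/C$. The denominator then has modulus at least $\sinh(m\operatorname{Re}\zeta)$, which proves (1).

For (2), write $BG$ as a telescoping sum of the operators $BG(1-\chi_m)$, with $m$ running over the multiples of $\lceil|\mu|^{-1/2}\rceil$.

For (3), take $\mu=r^{-2}$. The vector $(1-\chi_{m'})^kG^kv$ is supported on $\{N\le m+4m'\}$. So the part of $G^kv$ outside this set has norm at most $Ce^{-2m'/A_0r}\|G^kv\|$. Now sum over multiples $m'$ of $\lceil r\rceil$. ∎

For $m\in\mathbb N$, let $\Pi_i=1-S_i^mS_i^{*m}$. This is the projection onto the states with fewer than $m$ zeros on top of stack $i$. Let $\Pi_0=\Pi_1\Pi_2P+(1-P)$.

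**Lemma 2.6.** *Let $R,s\ge1$ and $G=G_R$.*

1. *$\|DGf\|\le CR^{-1}\|f\|$, and $\|(H_c-H)G\|\le C|c-c^0|R^{-2}$ for all $c\in\mathbb C^4$.*
2. *$\|\Pi_i\nabla_iG\|\le Cm^{1/2}R^{-3/2}$ and $\|\Pi_iG\|\le C(m/R)^{3/2}$ for $i=1,2$.*
3. *$\|\Pi_0G\|\le C(m/R)^2$ and $\|\Pi_0G_sG\|\le Cm^3/(sR^2)$.*
4. *If $|b(k)|\le|mk|^{5/2}$ on $[-\pi,\pi]^2$, then $\|G\,\mathrm{Toep}(b)\,G\|\le C(m/R)^{5/2}$.*

*Proof.* On the range of $1-P$ we have $G=(1+R^2)^{-1}$, and the bounds are clear. On the range of $P$ we have $H=y_1\Delta_1+y_2\Delta_2$, where $\Delta_i=\nabla_i^*\nabla_i$. The functions $\prod_i\sin(k_i(x_i+1))$ diagonalize $\Delta_1$ and $\Delta_2$, with eigenvalues comparable to $k_1^2$ and $k_2^2$. Hence
$$\|\nabla_iG\|\le C/R,\qquad\|\Delta_iG\|+\|\nabla_1\nabla_2G\|\le C/R^2.$$
The operator $H_c-H$ is a combination of $\Delta_1,\Delta_2,\nabla_1\nabla_2,\nabla_1^*\nabla_2$ and their adjoints, and $\nabla_i^*=-S_i^*\nabla_i$. This proves (1).

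For (2), note that $G$ is $(1+R^2y_i\Delta_i)^{-1}$ times a contraction. In the single variable $x_i$, the squared Hilbert–Schmidt norm of $\Pi_i\nabla_i(1+R^2y_i\Delta_i)^{-1}$ is at most
$$Cm\int_0^\pi k^2(1+R^2k^2)^{-2}\,dk\le CmR^{-3}.$$
Also $\Pi_i=\Pi_i(1-S_i^m)$ gives $\|\Pi_if\|\le m\|\Pi_i\nabla_if\|$. This proves (2). Applied in both variables, the last inequality gives the first bound in (3). The second follows because the squared Hilbert–Schmidt norm of $\Pi_1\Pi_2G_sG$ on $\ell^2(\mathbb N_0^2)$ is at most
$$Cm^6\int k_1^2k_2^2\,(R|k|)^{-4}(1+s^2|k|^2)^{-2}\,dk\le Cm^6R^{-4}s^{-2}.$$

For (4), let $\|f\|=1$ and extend $g=PGf$ by zero to $\mathbb Z^2$. Up to sign, its second difference in direction $i$ is $\Delta_ig$ plus a term supported on the line $x_i=-1$. The first has norm at most $CR^{-2}$. The second has norm at most $CR^{-3/2}$, by (2) with $m=1$. Splitting the Fourier integral at $|k_i|=1/R$ gives
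$$\big\||k_i|^{5/4}\widehat g\big\|\le CR^{-5/4}+CR^{3/4}R^{-2}+CR^{-3/2}\Big(\int_{1/R}^\infty k^{-3/2}dk\Big)^{1/2}\le CR^{-5/4}.$$
Now (4) follows from the Cauchy–Schwarz inequality. ∎

By Lemmas 2.5(2) and 2.6(1) and a Neumann series, the map $c\mapsto G_{r,c}\in\mathcal B_{A_0r}$ is holomorphic and bounded on a complex neighborhood of $c^0$, uniformly in $r$.

### 2.4 The transfer operator

Let $|\pi_i|$ be the total mass of $\pi_i$. From now on $\zeta=2\sqrt{|\pi_1|}+2\sqrt{|\pi_2|}$ and $y_i=\sqrt{|\pi_i|}/\zeta$.

**Proposition 2.7.** *There are a space $\mathcal H$ as above, finitely many unit vectors $\Omega_\iota\in\mathcal H$ and numbers $\varpi_\iota>0$, none of which depend on $\phi$, and real operators $T,T'\in\mathcal A_2$, with the following properties.*

1. *$T$ and $T'$ anticommute with $J$ and converge to $1-H$ as $\phi\to0$.*
2. *$S_i^*\Omega_\iota=0$ and $N_i\Omega_\iota=\Omega_\iota$ for $i=1,2$. Each $P\Omega_\iota$ equals $\Omega_\iota$ or $0$, and the first case occurs.*
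3. *For $0<t_1<\dots<t_k<2n$ and functions $f_1,\dots,f_k$, with $F_i=f_i(N_1-1,N_2-1)$,*
$$\mathsf Z_n\,\mathbb E_n\prod_if_i(\mathcal L_{t_i},\mathcal R_{t_i})=\zeta^{2n}\sum_\iota\varpi_\iota\big\langle\Omega_\iota,\,T^{2n-t_k}F_k\cdots T^{t_2-t_1}F_1T^{t_1-1}T'\Omega_\iota\big\rangle.\tag{2.6}$$

*Proof.* *Step 1: types.* The *type* of the dart $\mathfrak e_t$ consists of the $t$-th step of $(\mathcal L,\mathcal R)$, the two spins in its record, and the indicator of $t=1$. The group $\mathbb Z*(\mathbb Z/2)$ acts on darts through $\nu$ and $\alpha$. Given the nearby types, $\sigma^{\pm1}$ can be expressed in terms of $\nu^{\pm1}$ and $\alpha$.

Every vertex is the tail of exactly one dart which is the root or has step $(-1,0)$. Every face is to the right of exactly one dart which is the root or has step $(0,-1)$. So a degree is the distance between successive occurrences of such a dart as one turns around the vertex or face. Hence there is a ball $\mathsf B$ in the group, depending only on $\ell$, such that the view of $\mathfrak e$ is determined by the types of $g\mathfrak e$ for $g\in\mathsf B$. We may therefore write
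$$e^{\phi(\mathrm{view}(\mathfrak e))}=\prod_\vartheta\Big(1+\prod_{g\in\mathsf B}z_{\vartheta,g}\mathbf 1\{\mathrm{type}(g\mathfrak e)=\vartheta(g)\}\Big).$$
Here $\vartheta$ runs over the functions from $\mathsf B$ to the set of types. The $z_{\vartheta,g}$ are real, with $|z_{\vartheta,g}|\le(e^{\|\phi\|_\infty}-1)^{1/|\mathsf B|}$.

*Step 2: marks.* Expand the product over all $\mathfrak e$ and $\vartheta$ as a sum over sets $\mathcal I$ of pairs $(\mathfrak e,\vartheta)$. Encode $\mathcal I$ by the *marks*
$$\mathsf m(\mathfrak e)=\{(g,\vartheta):g\in\mathsf B,\ (g^{-1}\mathfrak e,\vartheta)\in\mathcal I\}.$$
Since $\mathsf B$ is connected, a family of marks arises in this way if and only if, for every dart $\mathfrak e$ and $a\in\{\nu,\alpha\}$,
$$\{(g,\vartheta)\in\mathsf m(\mathfrak e):ag\in\mathsf B\}=\{(g,\vartheta):g\in\mathsf B,\ (ag,\vartheta)\in\mathsf m(a\mathfrak e)\}.$$
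Call this common set the *label* of the link from $\mathfrak e$ to $a\mathfrak e$. For $a=\alpha$, it suffices to impose the condition at the earlier dart of each edge. The weight of $\mathcal I$ is a product over darts of a function of the type and the mark. This function equals $1$ for the empty mark, and tends to $0$ with $\phi$ for every other mark.

*Step 3: stacks.* At time $t$, stack $1$ lists the vertices on the branch of $\mathfrak T$ from the tail of $\mathfrak e_{t+1}$ down to the root vertex. The letter of a vertex consists of its spin and the label of the $\alpha$-link of the edge to its parent. The root vertex has a special symbol $\star$ in place of a label. Stack $2$ is defined in the same way from $\mathfrak T_*$. The head holds the label of the link from $\mathfrak e_t$ to $\mathfrak e_{t+1}$.

One application of $T$ reads the two top spins and sums over the step and the mark of the next dart. It checks the mark against the head and updates the head. It then adds a letter with the appropriate label, summing over its spin, or removes a letter after checking its label. A letter containing $\star$ is never removed. The weight is the one from Step 2, times $\sqrt{\pi_i(s)}/\zeta$ if the letter added to or removed from stack $i$ has spin $s$. The operator $T'$ does the same for the root dart.

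Let $\iota$ specify the spins $s,s'$ of the root vertex and root face and the label of the link from $\mathfrak e_{2n}$ to $\mathfrak e_1$. Let $\Omega_\iota$ be the corresponding state and let $\varpi_\iota=\pi_1(s)\pi_2(s')$. Then (2.6) follows from the Mullin bijection.

Finally, choose a real orthonormal basis of each letter space in which the letter $0$ is $\sum_s\sqrt{\pi_i(s)/|\pi_i|}\,(s,\emptyset)$. The terms of $T$ and $T'$ with empty mark then add up to $\sum_iy_i(S_i+S_i^*)P=1-H$. ∎

## 3 Renormalization of the transfer operator

In this section we show that $T$ is conjugate, on large scales, to a random walk. In Section 3.1 we solve the linearized problem at one scale. In Section 3.2 we iterate, and in Section 3.3 we pass from resolvents to powers. We use neither positivity nor self-adjointness of $T$.

**Theorem 3.1.** *Let $K$ be a sufficiently large integer. Let $T\in\mathcal A_2$ be real, and suppose that $\varepsilon=\|T-(1-H)\|$ is sufficiently small depending on $K$. Put $r_j=K^j$ and $\varepsilon_j=2^{-j}\varepsilon$. Then there are*

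- *a number $\rho$ and an admissible $c$, with $|\rho-1|+|c-c^0|\le C_K\varepsilon$;*
- *real gauge transformations $\Gamma_j=\Gamma(u^j,W^j)$, where $u^j,W^j$ have range $r_{j+1}$ and $r_j\|u^j\|+\|W^j\|\le C_K\varepsilon_j$,*

*such that the following holds. Let $T_0=T$ and $T_{j+1}=\Gamma_jT_j\Gamma_j^{-1}$. For each $j$ the inverse $X_j=(1+r_j^2(\rho-T_j))^{-1}$ exists, and*
$$\|X_j-G_{r_j,c}\|_{Ar_j}\le C_K\varepsilon_j.\tag{3.1}$$

By Lemma 2.3 and the Schwarz lemma, such gauge transformations satisfy
$$\|\Gamma_jV\Gamma_j^{-1}-V\|_{Ar_{j+1}}\le C_K\varepsilon_j\|V\|_{2Ar_j}.\tag{3.2}$$

### 3.1 The linearized problem

Fix $r\ge1$, and write $R=Kr$, $G=G_R$ and
$$\Lambda=G_RG_r^{-1}=K^{-2}+(1-K^{-2})G.$$
A *counterterm* is a real tuple $\tau=(\dot\rho,\dot c,u,W)$. Here $\dot\rho\in\mathbb R$, the vector $\dot c\in\mathbb R^4$ satisfies $\dot c_{(1,\pm1)}\ge0$, and $u,W$ are as in Section 2.2, with range at most $R$. We put
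$$|\tau|=r^2|\dot\rho|+|\dot c|+r\|u\|+\|W\|,\qquad\mathcal C\tau=\dot\rho-(H_{c^0+\dot c}-H)+\partial_uH+[W,H].$$

**Proposition 3.2.** *If $K$ is large enough, then for every $r\ge1$ and every real $V\in\mathcal B_{Ar}$ there is a counterterm with $|\tau|\le C_K\|V\|_{Ar}$ and*
$$\|K^2\Lambda V\Lambda-R^2G(\mathcal C\tau)G\|_{AR}\le\tfrac14\|V\|_{Ar}.$$

We write $O^*(x)$ for a quantity bounded by $C(\log K)^Cx$. We call an operator $Y$ *negligible* if $\|GYG\|=O^*(K^{-5/2})$. We call it *removable* if $Y-r^2\mathcal C\tau$ is negligible for a counterterm with $|\tau|=O^*(1)$. A sum of boundedly many removable operators is removable. So is the adjoint of a removable operator, since $(\mathcal C\tau)^*=\mathcal C(\dot\rho,\dot c,-u^*,-W^*)$. Note also that $r^2(1-P)$ is negligible.

**Lemma 3.3.** *If $Y$ is real, with norm $O^*(1)$ and range $O^*(r\sqrt K)$, then $r^2HY$ is removable.*

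*Proof.* By Lemma 2.4, $Y^\flat=\omega\Theta+W$, where $W=(1-\Theta)Y^\flat$. We have
$$r^2HY=r^2\big(\omega H-[W,H]\big)+r^2H(Y-Y^\flat)-\omega r^2H(1-\Theta)+r^2WH.$$
The first term is removable, using $\dot c=-\omega c^0$. The other three are negligible. Indeed $\|r^2HG\|\le K^{-2}$, while $\|(Y-Y^\flat)G\|$ and $\|(1-\Theta)G\|$ are $O^*(K^{-1/2})$ by (2.3) and Lemma 2.6(1). ∎

**Lemma 3.4.** *If $V$ is real, with norm at most $2$ and range $m=O^*(r)$, then $V$ is removable.*

*Proof.* Define $\Pi_0,\Pi_1,\Pi_2$ with this $m$, and let $\mathsf T_iV=S_i^{*m}VS_i^m$. Consider a monomial $\mathsf a_w\mathsf a_{w'}^*$ on stack $i$. If $w$ or $w'$ contains a nonzero letter, then $\mathsf T_i$ sends it to zero. Otherwise $\mathsf T_i$ sends it to $S_i^{(|w|-|w'|)}$. In both cases the monomial and its image agree between two factors $1-\Pi_i$. Thus
$$V=\mathsf T_iV+\Pi_iV'+V''\Pi_i,\qquad V'=V-\mathsf T_iV,\quad V''=(1-\Pi_i)V'.$$
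Write $V=PVP+(1-P)V+PV(1-P)$, and apply this decomposition to $PVP$ for $i=1$ and then for $i=2$. We obtain a bounded number of terms. Up to adjoints and an exchange of the stacks, each has one of the forms
$$\mathrm{Toep}(b),\qquad\Pi_1\mathsf T_2(PV'P),\qquad\Pi_0V',\qquad\Pi_1V'\Pi_2.$$
Here $V'$ is real with range $2m$ and norm at most $C$, and in the second form it has range $m$ on stack $2$. The symbol $b$ has real coefficients and degree at most $m$, and $\|b\|_\infty\le2$. The last form is negligible by Lemma 2.6(2). We treat the other three.

*Bulk terms.* By Bernstein's inequality, the derivatives of $b$ of order $l$ are $O(m^l)$. If $u_1,u_2$ are scalars and $W=0$, then by (2.5) the operator $P\,\mathcal C\tau$ has symbol
$$\dot\rho-\sum_d\dot c_d(2-2\cos d\cdot k)-2\mathrm i\sum_iy_iu_i\sin k_i.$$
Choose $\tau$ so that $r^2$ times this symbol agrees with $b$ to second order at $0$. The coefficient of $k_1k_2$ can be matched with $\dot c_{(1,\pm1)}\ge0$, and $|\tau|=O^*(1)$. The difference of the symbols is at most $C\min(|mk|^2,|mk|^3)\le C|mk|^{5/2}$. It is negligible by Lemma 2.6(4).

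*Edge terms.* We have $\mathsf T_2(PV'P)=\sum_{|d|\le m}V_dS_2^{(d)}P$, where each $V_d$ acts on stack $1$. The operator-valued symbol $\sum V_de^{\mathrm idk}$ is bounded by $C$. Let $Y=\sum V_d$. By Bernstein's inequality,
$$\mathsf T_2(PV'P)-YP=B\nabla_2\quad\text{with }\|B\|\le Cm.$$
The term $\Pi_1B\nabla_2$ is negligible by Lemma 2.6(1) and (2). It remains to remove $\Pi_1YP$. Set
$$v=\sum_{k=0}^{m-1}S_1^{*k}\Pi_1Y,\qquad\widetilde v=\Pi_1v^\flat,$$
using the one-stack version of Lemma 2.4. Then $v=\Pi_1v$ and $\|v\|\le Cm$. Since $S_1^{*m}\Pi_1=0$, we also have $\nabla_1^*v=\Pi_1Y$.

Take $u_1=-\widetilde v/(y_1r^2)$ and $u_2=0$. This choice is balanced, and $r\|u\|=O^*(1)$. By (2.5),
$$r^2\partial_uH-\Pi_1YP=\big(\nabla_1^*\Pi_1(v^\flat-v)-\Pi_1\widetilde v\,\nabla_1\big)P.$$
Put this between two factors $G$. By Lemma 2.6 and (2.3), the two terms have norms at most
$$Cm^{1/2}R^{-3/2}\cdot m^2R^{-1}\qquad\text{and}\qquad C(m/R)^{3/2}\cdot mR^{-1}.$$
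Both are $O^*(K^{-5/2})$.

*Corner terms.* Let $s=r\sqrt K$. Apply Lemma 2.5(1) with $\mu=s^{-2}$ to get $\chi$ with $\|\chi\|\le K^{-3}$ such that $(1-\chi)G_s$ has range $O^*(s)$. Put $Y=K(1-\chi)G_s\Pi_0V'$. Its norm is $O^*(1)$ by Lemma 2.6(3), and
$$\Pi_0V'=r^2HY+(1-\chi)G_s\Pi_0V'+\chi\Pi_0V'.$$
The first term is removable by Lemma 3.3. The second is negligible because $\|GG_s\Pi_0\|\le Cm^3/(sR^2)=O^*(K^{-5/2})$. The third is negligible by the choice of $\chi$. ∎

*Proof of Proposition 3.2.* Assume $\|V\|_{Ar}=1$ and $K\ge20$. Truncate a decomposition of $V$ at range $m=\lceil8Ar\log K\rceil$. The discarded part has $\|\cdot\|_{AR}$-norm at most $2K^{-4}$, so it contributes at most $CK^{-2}$ to $K^2\Lambda V\Lambda$. We may therefore suppose that $V\in\mathcal A_m$ and $\|V\|\le2$. Now $\Lambda V\Lambda=G\widehat VG$, where
$$\widehat V=V+r^2HV+r^2VH+r^4HVH.$$
The last term is negligible, and the others are removable by Lemmas 3.3 and 3.4. So for some counterterm with $|\tau|=O^*(1)$, the operator
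$$E=K^2\Lambda V\Lambda-R^2G(\mathcal C\tau)G$$
satisfies $\|E\|=O^*(K^{-1/2})$.

We also have the crude bound $\|E\|_{A_0R}=O^*(K^2)$. This follows term by term from Lemmas 2.5(2) and 2.6(1), using (2.5) and $R^2G[W,H]G=[G,W]$. Lemma 2.2 now gives $\|E\|_{AR}=O^*(K^{-3/8})$, which tends to zero as $K\to\infty$. ∎

### 3.2 The iteration

*Proof of Theorem 3.1.* We first describe one step. Suppose that
$$X=(1+r^2(\rho-T))^{-1}=G_{r,c}+V.$$
Given a counterterm $\tau$, let $\Gamma=\Gamma(u,W)$ and define
$$X'=X\big(K^2-(K^2-1)X\big)^{-1},\qquad\mathcal N(c,V,\tau)=\Gamma X'(1+R^2\dot\rho X')^{-1}\Gamma^{-1}-G_{R,c+\dot c}.$$
Since $X'=(1+R^2(\rho-T))^{-1}$, we have
$$\big(1+R^2(\rho+\dot\rho-\Gamma T\Gamma^{-1})\big)^{-1}=G_{R,c+\dot c}+\mathcal N(c,V,\tau).\tag{3.3}$$

The formula for $\mathcal N$ makes sense for complex arguments. At $(c^0,0,0)$ the two inverses in it equal $\Lambda$ and $1$, which are bounded in $\mathcal B_{A_0R}$. By Neumann series and Lemma 2.3, $\mathcal N$ is a holomorphic map into $\mathcal B_{AR}$ on the ball
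$$|c-c^0|+\|V\|_{Ar}+|\tau|<1/C_K,$$
and it is bounded there by $C_K$, uniformly in $r$. It vanishes when $V=0$ and $\tau=0$. Its derivative in $(V,\tau)$ at $(c^0,0,0)$ is $K^2\Lambda V\Lambda-R^2G(\mathcal C\tau)G$. Choose $\tau$ by Proposition 3.2. Cauchy's estimates then give
$$\|\mathcal N(c,V,\tau)\|_{AR}\le\Big(\tfrac14+C_K\|V\|_{Ar}+C_K|c-c^0|\Big)\|V\|_{Ar}.\tag{3.4}$$

Start from $r=1$, $\rho_0=1$ and $c_0=c^0$, where the error is at most $C\varepsilon$. Apply (3.3) repeatedly. If $\varepsilon$ is small, then by induction the factor in (3.4) is at most $1/2$, the error at scale $r_j$ is at most $C\varepsilon_j$, and the $j$-th counterterm has size at most $C_K\varepsilon_j$. So the parameters $\rho_j,c_j$ converge to limits $\rho,c$, with
$$r_j^2|\rho-\rho_j|+|c-c_j|\le C_K\varepsilon_j.$$
The limit $c$ is admissible, since its two diagonal entries only increase. Replacing $\rho_j,c_j$ by $\rho,c$ changes the resolvents at scale $r_j$ by at most $C_K\varepsilon_j$. This proves (3.1). ∎

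### 3.3 Powers of the transfer operator

From now on $T$ is the operator of Proposition 2.7, and we use the notation of Theorem 3.1.

Let $\mu\in\Sigma$ with $|\mu|\ge r_j^{-2}$, and let $i\le j$ be the least index with $|\mu|\ge r_i^{-2}$. We have
$$\mu+\rho-T_i=r_i^{-2}X_i^{-1}\big(1+(\mu r_i^2-1)X_i\big).$$
If $X_i$ is replaced by $G_{r_i,c}$, the last factor has inverse $1+(r_i^{-2}-\mu)(\mu+H_c)^{-1}$. This is bounded in $\mathcal B_{Ar_i}$ by Lemma 2.5(2). Using (3.1) and a Neumann series, and then (3.2) at the scales $i,\dots,j-1$, we find that $\mu+\rho-T_j$ is invertible and
$$\big\|(\mu+\rho-T_j)^{-1}-(\mu+H_c)^{-1}\big\|_{Ar_j}\le C_K\varepsilon_i/|\mu|.\tag{3.5}$$

For $j\ge1$, let $\mathscr C_j$ be the following path of points $z=\rho+\mu$, from $-\mathrm i\rho/\sqrt3$ to $\mathrm i\rho/\sqrt3$. It runs inward along $\arg\mu=-5\pi/6$, then counterclockwise along $|\mu|=r_j^{-2}$, and then outward along $\arg\mu=5\pi/6$. On the two segments, $|z|\le\rho e^{-|\mu|/4}$.

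By (3.2), $\|T_j\|\le1.1$. The spectrum of $T_j$ is symmetric about $0$, since $JT_jJ=-T_j$. Hence (3.5) shows that $\mathscr C_j\cup(-\mathscr C_j)$ encloses the spectrum, and
$$T_j^t=Y_{j,t}+(-1)^tJY_{j,t}J,\qquad Y_{j,t}=\frac1{2\pi\mathrm i}\int_{\mathscr C_j}z^t(z-T_j)^{-1}\,dz.\tag{3.6}$$

Let $Q=P(1-H_c/2\rho)^2$. On $\ell^2(\mathbb N_0^2)$, the operator $1-H_c/2\rho$ is the transition matrix of a walk as in Theorem 2.1, killed on leaving the quadrant. We call this the *effective walk*.

**Lemma 3.5.** *For $r_{j-1}^2\le t\le r_j^2$ we have $\|T_j^t\|_{Ar_j}\le C_K\rho^t$. If $j\to\infty$ while $t/r_j^2$ stays in a compact subset of $(0,\infty)$, then*
$$\big\|\rho^{-t}Y_{j,t}X_j^{-k}-Q^tG_{r_j,c}^{-k}\big\|\to0\qquad\text{for }k=0,2,\tag{3.7}$$
*and $\|Q^tG_{r_j,c}^{-k}\|$ stays bounded.*

*Proof.* The first claim follows from (3.6), since the resolvent on $\mathscr C_j$ has $\|\cdot\|_{Ar_j}$-norm at most $C_K/|\mu|$.

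For the second, write $X_j^{-1}=(1-r_j^2\mu)+r_j^2(z-T_j)$. Then $(z-T_j)^{-1}X_j^{-k}$ equals $(1-r_j^2\mu)^k(z-T_j)^{-1}$ plus a polynomial in $z$. The integral of the polynomial part depends only on the endpoints of $\mathscr C_j$, and is $O(r_j^4\rho^t3^{-t/2})$.

In the remaining integral use the variable $r_j^2\mu$. By (3.5) and dominated convergence, we may replace $(z-T_j)^{-1}$ by $(\mu+H_c)^{-1}$, replace $(z/\rho)^t$ by $e^{t\mu/\rho}$, and extend the segments to infinity. The result is $e^{-tH_c/\rho}G_{r_j,c}^{-k}$. By the spectral theorem, this operator is bounded and differs from $Q^tG_{r_j,c}^{-k}$ by $o(1)$. ∎

## 4 The contribution of the root

In this section we follow an initial vector through the scales. We show that it becomes the corresponding vector for the effective walk, tensored with a fixed state at the bottom of the stacks.

Let $\delta\in\ell^2(\mathbb N_0^2)$ be the indicator of the origin. For $\psi\in\ell^2(\mathbb N_0^2)$ and $\kappa\in\mathcal K$, we view $\psi\otimes\kappa$ as a vector in $P\mathcal H$. Define
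$$\psi_j=G_{r_j,c}^2\delta,\qquad\psi_j^0=G_{r_j}^2\delta,\qquad\mathsf hv=\sum_{x\in\mathbb N_0^2}(x_1+1)(x_2+1)\,(Pv)(x)\in\mathcal K.$$
We also apply $\mathsf h$ to scalar functions. On exponentially decaying vectors $\mathsf hH=0$. Hence $\mathsf hG_r=\mathsf h$ and $\mathsf h\psi_j^0=1$.

**Proposition 4.1.** *Let $\xi$ be supported on $\{N\le3\}$, with $\|\xi\|\le2$, and let $\xi_j=\Gamma_{j-1}\cdots\Gamma_0\xi$. There is $\kappa\in\mathcal K$ with $\|\kappa-\mathsf h\xi\|\le CK^{-1}+C_K\varepsilon$ such that*
$$X_j^2\xi_j=\psi_j\otimes\kappa+o(\|\psi_j\|)\qquad\text{as }j\to\infty.$$
*The same holds with $X_j^*$ and $(\Gamma_j^{-1})^*$ in place of $X_j$ and $\Gamma_j$.*

Write $\|v\|_{(j)}=\|e^{N/2Ar_j}v\|$ and $|v|_j=r_j^3\|v\|_{(j)}$. We use the same notation on $\ell^2(\mathbb N_0^2)$ and on $\mathcal K$, so that $|\psi\otimes\kappa|_j=|\psi|_j\|\kappa\|_{(j)}$. By (2.1), the algebra $\mathcal B_{Ar_j}$ acts boundedly for these norms. We have
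$$\|\mathsf hv\|_{(j)}\le C|v|_j,\qquad|\psi_j^0|_j\le C,\qquad\|\psi_j\|_{(j)}\le C\|\psi_j\|.\tag{4.1}$$
The first bound is the Cauchy–Schwarz inequality. The others follow from Lemma 2.5(3) and from Lemma 2.6(3) with $m=1$.

**Lemma 4.2.** *Let $\Phi_j=(K^{-2}+(1-K^{-2})G_{r_{j+1},c})^2$, so that $\Phi_j\psi_j=\psi_{j+1}$. If $\varepsilon$ is small enough, then*
$$|\Phi_jv-\psi^0_{j+1}\otimes\mathsf hv|_{j+1}\le CK^{-1}|v|_j.$$

*Proof.* Replacing $c$ by $c^0$ costs $C_K\varepsilon|v|_j$, so assume $c=c^0$. Write $r=r_j$, $R=r_{j+1}$ and $G=G_R$.

Suppose first that $v$ is supported on $\{N<m\}$, where $m\ge r$. We claim that
$$\|G^2(v-\delta\otimes\mathsf hv)\|\le C(m/R)^4\|v\|.\tag{4.2}$$
The claim is clear for $(1-P)v$, so assume $v=Pv$. The sine transform of $v-\delta\otimes\mathsf hv$ is
$$\sum_xv(x)\sin(k_1(x_1+1))\sin(k_2(x_2+1))-\sin k_1\sin k_2\,\mathsf hv.$$
For $|k|\le1/m$ it has norm at most $Cm^5|k|^4\|v\|$, by Taylor's formula and $\sum_x\|v(x)\|\le m\|v\|$. For $|k|>1/m$ we bound the two terms separately, using Plancherel's theorem and $\|\mathsf hv\|\le m^3\|v\|$. In both regions the transform divided by $|k|^4$ has $L^2$ norm at most $Cm^4\|v\|$. This proves (4.2).

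By Lemma 2.6(3), $\|G^2v\|\le\|Gv\|\le C(m/R)^2\|v\|$. Expanding $\Phi_j$ and applying Lemma 2.5(3), we obtain
$$\|\Phi_jv-\psi_{j+1}^0\otimes\mathsf hv\|_{(j+1)}\le Ce^{m/2AR}(m/R)^4\|v\|.$$
For general $v$, apply this to the parts of $v$ on $\{lr\le N<(l+1)r\}$, $l\ge0$. Their norms are at most $e^{-l/2A}\|v\|_{(j)}$. The sum over $l$ is at most $CK^{-4}\|v\|_{(j)}$, as required. ∎

*Proof of Proposition 4.1.* Let $\omega_j=\mathsf h\psi_j$. We have $\omega_0=1+O(C_K\varepsilon)$. By Lemma 4.2 and (4.1),
$$|\omega_{j+1}-\omega_j|\le CK^{-1}|\psi_j|_j,\qquad|\psi_{j+1}|_{j+1}\le C|\omega_j|+CK^{-1}|\psi_j|_j.$$
For $K$ large, induction gives
$$\omega_{j+1}\ge\omega_j/2>0,\qquad|\psi_j|_j\le C\omega_j.\tag{4.3}$$

The vectors $v_j=X_j^2\xi_j$ satisfy
$$v_{j+1}=\big(K^{-2}+(1-K^{-2})X_{j+1}\big)^2\,\Gamma_jv_j.$$
So by (3.1) and (2.2),
$$|v_{j+1}-\Phi_jv_j|_{j+1}\le C_K\varepsilon_j|v_j|_j.\tag{4.4}$$
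Write $v_j=\psi_j\otimes\kappa_j+g_j$ with $\mathsf hg_j=0$, and let $b_j=|g_j|_j/\omega_j$. Put
$$f_j=v_{j+1}-\psi_{j+1}\otimes\kappa_j=\Phi_jg_j+(v_{j+1}-\Phi_jv_j).$$
Then $\kappa_{j+1}-\kappa_j=\mathsf hf_j/\omega_{j+1}$ and $g_{j+1}=f_j-\psi_{j+1}\otimes(\kappa_{j+1}-\kappa_j)$. We bound $f_j$ by Lemma 4.2 and (4.4). With (4.1) and (4.3), this gives
$$b_{j+1}+\|\kappa_{j+1}-\kappa_j\|_{(j+1)}\le CK^{-1}b_j+C_K\varepsilon_j\big(b_j+\|\kappa_j\|_{(j)}\big).$$

Initially $b_0\le C$ and $\|\kappa_0-\mathsf h\xi\|_{(0)}\le C_K\varepsilon$. Since $\sum\varepsilon_j=2\varepsilon$, the recursion shows first that $b_j+\|\kappa_j\|_{(j)}\le C$, then that $\sum b_j\le C$, and finally that
$$\sum_j\|\kappa_{j+1}-\kappa_j\|\le CK^{-1}+C_K\varepsilon.$$
So $\kappa_j$ converges to a limit $\kappa$ with the stated bound. By (4.1), $\|g_j\|\le Cb_j\|\psi_j\|=o(\|\psi_j\|)$.

The only properties of $X_j$ and $\Gamma_j$ that we used are the conjugation relation, (3.1) and (2.2). These also hold for $X_j^*$ and $(\Gamma_j^{-1})^*$. ∎

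## 5 Convergence of interacting tree-weighted maps

In this section we prove the main theorems. In Section 5.1 we compare the contour walk with the effective walk. In Section 5.2 we prove tightness, and in Section 5.3 we show that the effective walk is uncorrelated. Constants may now depend on $K$ and $\phi$.

Let $\theta$ and $p$ be the parameters of the effective walk in Theorem 2.1. Since $c$ is close to $c^0$, we have $p<3$. Let $Z=(Z^1,Z^2)$ be the limit of its excursion of $4n$ steps, divided by $\sqrt n$.

### 5.1 Comparison with the effective walk

**Proposition 5.1.** *We have $\mathsf Z_n\sim C(\zeta\rho)^{2n}n^{-p-1}$ with $C>0$. The finite-dimensional distributions of $n^{-1/2}(\mathcal L_{\lfloor2nt\rfloor},\mathcal R_{\lfloor2nt\rfloor})$ converge to those of $Z$.*

*Proof.* Choose $j$ with $r_{j-1}^2\le2n<r_j^2$. By Theorem 2.1, the spectral measure of $H_c$ at $\delta$ gives mass at most $C\langle\delta,Q^t\delta\rangle\le Ct^{-p-1}$ to $[0,1/t]$. Since $p+1<4$,
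$$\|\psi_j\|^2=\langle\delta,G_{r_j,c}^4\delta\rangle\le Cn^{-p-1}.\tag{5.1}$$

Apply (2.6) at times $t_i=\lfloor2ns_i\rfloor$, where $0<s_1<\dots<s_k<1$, with functions $f_i(\cdot/\sqrt n)$, where the $f_i$ are bounded and Lipschitz. Gauge transformations commute with the $F_i$. We may therefore replace $T$ by $T_j$, provided that we replace the right and left vectors by
$$\xi_j=\Gamma_{j-1}\cdots\Gamma_0T'\Omega_\iota,\qquad\eta_j=(\Gamma_{j-1}^{-1})^*\cdots(\Gamma_0^{-1})^*\Omega_\iota.$$
Let $\kappa_\iota,\kappa'_\iota$ be the vectors which Proposition 4.1 assigns to these two sequences. For $t$ comparable to $n$, the case $k=2$ of (3.7) gives
$$\rho^{-t}Y_{j,t}\xi_j=Q^t\delta\otimes\kappa_\iota+o(\|\psi_j\|),\qquad\rho^{-t}Y_{j,t}^*\eta_j=Q^t\delta\otimes\kappa'_\iota+o(\|\psi_j\|),\tag{5.2}$$
and $\|Q^t\delta\|\le C\|\psi_j\|$.

Expand each power of $T_j$ by (3.6). Use (5.2) for the two outer powers and (3.7) for the others. After division by $\rho^{2n-1}$, the total error is $o(\|\psi_j\|^2)$.

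A term which uses both summands of (3.6) contains a factor $Q^sF_iJQ^t$. By halving exponents, we may take $s,t$ comparable to $n$ while keeping powers of $Q$ of order $n$ on the two end vectors. Now
$$2F_iJ=\nabla_1F_iJ+F_iJ\nabla_1-[F_i,S_1]J,$$
and the norms of $Q^s\nabla_1$, $\nabla_1Q^t$ and $[F_i,S_1]$ tend to zero. So these terms are also $o(\|\psi_j\|^2)$. The two remaining terms are equal, because $J\eta_j=\eta_j$, $J\xi_j=-\xi_j$ and the exponents add up to $2n-1$.

Finally, approximate $\kappa_\iota$ by a vector of bounded length. This lets us replace $F_i$ by the multiplication operator $\widetilde F_i=f_i(x/\sqrt n)$ on $\ell^2(\mathbb N_0^2)$. By (5.1), the right side of (2.6) equals
$$\zeta^{2n}\rho^{2n-1}\Big(2C_*\big\langle\delta,Q^{2n-t_k}\widetilde F_k\cdots\widetilde F_1Q^{t_1-1}\delta\big\rangle+o(n^{-p-1})\Big),\qquad C_*=\sum_\iota\varpi_\iota\langle\kappa'_\iota,\kappa_\iota\rangle.$$

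We have $\mathsf hT'\Omega_\iota\to\mathsf h\Omega_\iota$ as $\phi\to0$, and $\|\mathsf h\Omega_\iota\|=\|P\Omega_\iota\|$. So by Proposition 4.1, for $K$ large and $\phi$ small, $C_*$ is close to $\sum_\iota\varpi_\iota\|P\Omega_\iota\|^2$ and is therefore positive. Both claims now follow from Theorem 2.1, the first by taking $f_i=1$. ∎

### 5.2 Tightness

For $s\le t$, the $\mathfrak T$-distance between the tails of $\mathfrak e_{s+1}$ and $\mathfrak e_{t+1}$ is
$$\mathsf d(s,t)=\mathcal L_s+\mathcal L_t-2\min_{[s,t]}\mathcal L.$$
The weight in (1.1) does not depend on the root. So moving the root along the tour preserves $\mathbb P_n$, and
$$\text{the law of }\big(\mathsf d(a+s,a+t)\big)_{0\le s\le t\le n}\text{ does not depend on }a\in\{0,\dots,n\}.\tag{5.3}$$

**Lemma 5.2.** *The convergence to $Z$ in Proposition 5.1 holds in the uniform topology.*

*Proof.* Let $n/3\le s<t\le5n/3$. Choose $1\le i\le j$ with $r_{i-1}^2\le t-s\le r_i^2$, and write $\mathrm{ad}\,V=[N_1,V]$. By Lemma 3.5 and (2.1),
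$$\|\mathrm{ad}^4(T_i^{t-s})\|_{2Ar_i}\le Cr_i^4\rho^{t-s}.$$
Gauge transformations commute with $\mathrm{ad}$, so (3.2) gives $\|\mathrm{ad}^4(T_j^{t-s})\|\le C(t-s)^2\rho^{t-s}$. By (2.6),
$$\mathsf Z_n\,\mathbb E_n(\mathcal L_t-\mathcal L_s)^4=\zeta^{2n}\sum_\iota\varpi_\iota\big\langle(T_j^*)^{2n-t}\eta_j,\ \mathrm{ad}^4(T_j^{t-s})\,T_j^{s-1}\xi_j\big\rangle.$$
Using (3.6), (5.1), (5.2) and Proposition 5.1, we obtain $\mathbb E_n(\mathcal L_t-\mathcal L_s)^4\le C(t-s)^2$.

Kolmogorov's criterion gives tightness of the rescaled increments of $\mathcal L$ on $[n/3,5n/3]$. We have
$$|\mathcal L_t-\mathcal L_s|\le\mathsf d(s,t)\le2\Big(\max_{[s,t]}\mathcal L-\min_{[s,t]}\mathcal L\Big).$$
So (5.3) transfers the bound on the modulus of continuity to $[0,n]$ and $[n,2n]$. The same argument applies to $\mathcal R$. ∎

### 5.3 Identification of the limit

**Lemma 5.3.** *We have $\theta=\pi/2$.*

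*Proof.* By (5.3) and Lemma 5.2, for $0<t<1/2$,
$$Z^1_t\overset{d}{=}Z^1_{1/2}+Z^1_{1/2+t}-2\min_{[1/2,\,1/2+t]}Z^1.$$
Normalize $Z^1$ to have unit quadratic variation, divide by $\sqrt t$, and let $t\to0$. By local absolute continuity and Blumenthal's zero-one law, the right side converges in law to $B_1-2\min_{[0,1]}B$, where $B$ is a standard Brownian motion. By Pitman's theorem [Pit75], this variable has density proportional to $x^2e^{-x^2/2}$ on $(0,\infty)$.

In the coordinates of Theorem 2.1, $Z^1$ is the distance to the line containing one side of the cone. So the left side converges in law to $\operatorname{Im}z$, where $z$ has density proportional to $(\operatorname{Im}z^p)^2e^{-|z|^2/2}$ on $\{0<\arg z<\theta\}$.

If $\theta<\pi/2$, then $\operatorname{Im}z\le|z|\sin\theta$. The tail of $\operatorname{Im}z$ is then $O(e^{-ax^2})$ for some $a>1/2$, which is too small.

If $\theta>\pi/2$, then the cone contains $\{|\operatorname{Re}z|\le1,\ \operatorname{Im}z\ge x_0\}$ for some $x_0$. The density of $\operatorname{Im}z$ at large $x$ is then at least a constant times $x^{2p}e^{-x^2/2}$. This is too large, since $p>1$. ∎

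*Proof of Theorems 1.1 and 1.2.* By Lemma 5.3, $p=2$ and the effective walk is uncorrelated. Theorem 1.1 follows from Proposition 5.1, with $\mathsf g=(\zeta\rho)^2$. An uncorrelated Brownian excursion in the quadrant is a pair of independent one-dimensional excursions, so Theorem 1.2 follows from Lemma 5.2. ∎

*Proof of Corollary 1.3.* Take $\mathbb S=\{\pm1\}$, $\pi_1\equiv1$ and $\pi_2\equiv1/2$. For a dart from $v$ to $v'$ with the face $f$ to its right, let
$$\phi=\frac\beta2\,\mathsf s_v\mathsf s_{v'}+\frac{x_{\deg v}}{\deg v}+\frac{x^*_{\deg f}}{\deg f}.$$
This is a function of the view. Under $\mathbb P_n$ the map has the stated law, and $\mathfrak T$ is uniform given the map. The claims follow from Theorems 1.1 and 1.2, since uniform convergence of contour functions implies Gromov–Hausdorff convergence of the trees they encode. ∎
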